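\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}\newcommand{\bC}{\mathbf C}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}\newcommand{\bZ}{\mathbf Z}
\newcommand{\calC}{\mathcal C}\newcommand{\calF}{\mathcal F}\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}\newcommand{\calM}{\mathcal M}\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\ab}{|\cdot|}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\Ind}{Ind}
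\DeclareMathOperator{\Sat}{Sat}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The Hodge conjecture for moduli of special $K3^{[2]}$-fourfolds of degree 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calM_d$ be the special divisor of discriminant $d$ in the moduli space of $K3^{[2]}$-fourfolds of degree $2$. For $8\nmid d$, we prove that the pure cohomology of its period space is spanned, in every even degree, by Noether--Lefschetz cycles and their products with the Hodge class. The Hodge and Tate conjectures follow in every codimension for its toroidal compactifications. The same holds for the moduli of K3 surfaces of any degree, and for every orthogonal modular variety of odd dimension at most $21$ attached to the stable orthogonal group of a lattice with cyclic discriminant group. When $8\mid d$, we obtain every codimension except $9$ and $10$. The main step shows that the long blocks of the relevant Arthur parameters have level one, however large the discriminant is.
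\end{abstract}

\maketitle

\section{Introduction}

This paper is about algebraic cycles on some moduli spaces of hyperk\"ahler fourfolds. The Noether--Lefschetz locus in the moduli space of $K3^{[2]}$-fourfolds of degree $2$ is a union of special divisors $\calM_d$ of dimension $19$, with $d\equiv0,2,4\bmod 8$. Petok~\cite{Pet} proved that $\calM_d$ is of general type for $d>224$. For such $d$ there is no unirational parametrization from which to read off cycles. There are still the evident cycles, along which the Picard rank jumps further. We ask whether these account for all the Hodge classes.

\subsection{Statement of main theorem}
Let $L$ be an even lattice of signature $(2,n)$, with discriminant group $D(L)=L^\vee/L$ and period domain $\Omega_L^+$. Let $\Gamma\subseteq O^+(L)$ be a group containing all elements of determinant $1$ that act trivially on $D(L)$. Put
\[X=\Gamma\backslash\Omega_L^+,\]
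and let $\lambda\in H^2(X,\bQ)$ be the class of the Hodge bundle. A negative definite sublattice $N\subset L$ of rank $j$ defines a \emph{Noether--Lefschetz cycle} $Z_N\subset X$ of codimension $j$, the image of the periods orthogonal to $N$. Write $R^r(X)$ for the $\bQ$-span of the classes $\lambda^{r-j}[Z_N]$ with $0\le j\le r$. It lies in the \emph{pure part} $W_{2r}H^{2r}(X,\bQ)$, the lowest step of the weight filtration. The pure part is all of $H^{2r}(X,\bQ)$ when $2r<n-1$.

\begin{theorem}\label{thm:main}
Suppose that $n$ is odd and $3\le n\le21$. Let $c$ be an odd integer such that $D(L)$ can be generated by $c$ elements. Then
\[W_{2r}H^{2r}(X,\bQ)=R^r(X)\qquad\text{whenever } |2r-n|\ge c.\]
In particular, if $D(L)$ is cyclic, this holds for every $r$.
\end{theorem}

By a \emph{toroidal compactification} of $X$ we mean a quotient $\overline X=\overline{X}{}'/(\Gamma/\Gamma')$. Here $\Gamma'\subset\Gamma$ is a neat normal congruence subgroup, and $\overline{X}{}'$ is an equivariant smooth projective toroidal compactification of $\Gamma'\backslash\Omega_L^+$ with simple normal crossing boundary. The variety $\overline X$ is projective, has finite quotient singularities, and can be defined over a number field.

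\begin{theorem}\label{thm:hodge}
Keep the hypotheses of Theorem~\ref{thm:main}, and let $|2r-n|\ge c$.
\begin{enumerate}
\item The space $H^{r,r}(\overline X)$ is spanned by algebraic classes. Hence the Hodge conjecture holds for $\overline X$ in codimension $r$.
\item The Tate conjecture holds in codimension $r$, for every $\ell$, for every model of $\overline X$ over a number field.
\item If $L$ has no proper even overlattice, then all of $H^{2r}(\overline X,\bQ)$ is algebraic. Hence the Tate conjecture holds in codimension $r$ for the reductions of $\overline X$ at all but finitely many primes.
\end{enumerate}
\end{theorem}

The normalization of a component of $\calM_d$ is open in a variety $\calF_d$ of the above form, attached to a lattice $K_d^\perp$ of signature $(2,19)$ \cite[\S2.4]{Pet}. This lattice is the sum of a unimodular lattice and a lattice of rank $3$. The Gram matrices in \cite[Proposition 3.1]{Pet} show that $D(K_d^\perp)$ is cyclic for $d\equiv2,4\bmod8$.

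\begin{cor}\label{cor:Md}
If $8\nmid d$, the toroidal compactifications of $\calF_d$ satisfy the Hodge conjecture, and the Tate conjecture over number fields, in every codimension. If $8\mid d$, they satisfy both in every codimension other than $9$ and $10$.
\end{cor}

The closest earlier results are due to Bergeron--Millson--M\oe glin \cite{BMM} and Bergeron--Li--Millson--M\oe glin \cite{BLMM}. They show, at any level, that classes of type $(r,r)$ come from special cycles when $r<(n+1)/3$, and they expect this bound to be sharp \cite[\S1]{BLMM}. For $n=19$, their work covers the classes of type $(r,r)$ for $r\le6$, and all of $H^{2r}$ for $r\le4$. Like them, we use Arthur's classification and the theta correspondence.

Beyond their range two things can go wrong. Classes of even degree can come from cusp forms on $\GL_k$ with $k>1$, and central $L$-values can vanish and obstruct the theta lift. We prove that the cusp forms responsible for either problem are unramified at every prime (Theorem~\ref{thm:levelone}). They therefore belong to a list of eleven found by Chenevier and Lannes \cite{CL}, and we check that no member of the list causes trouble. This list has been applied to moduli spaces that are smooth and proper over $\bZ$, as in \cite{BF}. Here the discriminant is arbitrary, and the absence of ramification comes from a branching law.

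\subsection{Relationship to $\calK_d$ and $\calC_d$}
The moduli space $\calK_d$ of quasi-polarized K3 surfaces of degree $d$ is attached to a lattice with discriminant group $\bZ/d$. Theorem~\ref{thm:main} and Theorem~\ref{thm:hodge}(1),(2) therefore apply to it for every $d$ and every $r$. Part (3) applies when $d/2$ is squarefree. For $d=2$, Canning, Oprea and Pandharipande \cite{COP} showed by geometric means that the even cohomology is tautological.

The period space of the divisor $\calC_d$ of special cubic fourfolds has cyclic discriminant group when $9\nmid d$ \cite[\S3.2]{Has}, so every codimension is covered there too. For $9\mid d$ one takes $c=3$. The case $n=21$ includes the period spaces of O'Grady tenfolds with a split polarization of degree prime to $3$.

\begin{remark}
Some bound on $n$ is needed in Theorem~\ref{thm:main}: Horinaga and Ma \cite{HM} construct a holomorphic $22$-form for a lattice with $n=25$ and $|D(L)|=2$. We make no claim about resolutions of the quotient singularities of $\overline X$. As in \cite{BLMM,HM}, our proofs use Arthur's classification \cite{Art}, and so inherit its reliance on the twisted weighted fundamental lemma.
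\end{remark}

\subsection{Overview}
In \S\ref{s:basics} we state the results that we use. In \S\ref{s:general} we prove the level one theorem, which holds for all odd $n$. In \S\ref{s:specific} we deduce Theorem~\ref{thm:main}, treating cuspidal and residual representations in turn. The boundary is handled in \S\ref{s:boundary}.

\section{Basic notions and definitions}\label{s:basics}

Throughout, $n=2m-1$ is odd, $V=L\otimes\bQ$ and $G=\SO(V)$. Theorem~\ref{thm:main} is trivial for $c\ge n$, so we assume $c\le n-2$. Parabolic induction is normalized. For an unramified representation $\pi$, we write $\Sat(\pi)$ for the multiset of eigenvalues of its Satake parameter in the standard representation of the $L$-group.

\subsection{Lattices and modular varieties}\label{ss:lattices}
(Reference: \cite{BLMM}.) Let $K_p\subset\SO(L\otimes\bZ_p)$ be the subgroup acting trivially on the discriminant group, and let $K=\prod_pK_p$. The unimodular Jordan component of $L\otimes\bZ_p$ has rank at least $n+2-c$. For $p=2$ it is a sum of even lattices of rank $2$. So for every $p$ we can write
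\begin{equation}\label{eq:split}
L\otimes\bZ_p=\Lambda_p\oplus\Lambda_p',\qquad \Lambda_p\text{ unimodular of even rank }n+2-c.
\end{equation}
For any such splitting, $\SO(\Lambda_p)$ lies in $K_p$ and is a hyperspecial subgroup of $\SO(\Lambda_p\otimes\bQ_p)$.

The variety $X$ is a finite quotient of a component of the Shimura variety $S_K$ of $G$. Let $S_K^*$ be the Baily--Borel compactification, and let $K_\infty=\SO(2)\times\SO(n)$. The theorems of Looijenga, Saper--Stern and Borel--Casselman give
\begin{equation}\label{eq:matsushima}
IH^j(S_K^*,\bC)=\bigoplus_\pi H^j(\mathfrak g,K_\infty;\pi_\infty)\otimes\pi_f^K.
\end{equation}
The sum runs over the summands in a decomposition of the discrete spectrum of $G$ into irreducibles. We choose each summand either cuspidal or \emph{residual}, that is, orthogonal to the cusp forms. Restriction to $S_K$ sends a harmonic form to its de Rham class. By the decomposition theorem, its image is the pure part of $H^j(S_K,\bC)$.

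\subsection{Arthur parameters}\label{ss:arthur}
(References: \cite{Art,MR,Tai}.) Let $F$ be a totally real field. A \emph{parameter} is a formal sum of distinct \emph{blocks}
\[\psi=\tau_1[d_1]\boxplus\dots\boxplus\tau_b[d_b].\]
Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{m_i}$ over $F$, symplectic if $d_i$ is odd and orthogonal if $d_i$ is even, and $\sum m_id_i=2m$. At an unramified place with residue field of order $q$, the Satake parameter of $\psi$ consists of the strings
\[\alpha q^{(d_i-1)/2},\ \alpha q^{(d_i-3)/2},\ \dots,\ \alpha q^{-(d_i-1)/2},\qquad\alpha\in\Sat(\tau_{i,v}).\]
By Jacquet--Shalika \cite{JSh}, we have $q^{-1/2}<|\alpha|<q^{1/2}$, and an isobaric sum of cuspidal representations is determined by almost all of its Satake parameters.

The \emph{weights} at a real place are the eigenvalues of the infinitesimal character. We only consider $\psi$ whose weights are distinct elements of $\frac12+\bZ$. Let $\calS_\psi\cong\{\pm1\}^b$ have one generator $s_i$ for each block. It maps to the component group $\calS_{\psi_v}$ of the centralizer of each localization $\psi_v$. Arthur's sign character is
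\begin{equation}\label{eq:epsilon}
\varepsilon_\psi(s_i)=\prod_{j\,:\,d_j\not\equiv d_i\ (2)}\varepsilon(\tfrac12,\tau_i\times\tau_j)^{\min(d_i,d_j)}.
\end{equation}

\begin{theorem}[{\cite{Art}, \cite[\S\S2.1--2.3]{MR}}]\label{thm:AMF}
Let $U$ be a quadratic space of dimension $2m+1$ over $F$. Every representation in the discrete spectrum of $\SO(U)$ with regular integral infinitesimal character has a parameter $\psi$, with the same weights and almost everywhere the same Satake parameters. An irreducible $\pi=\otimes\pi_v$ that has the Satake parameters of $\psi$ almost everywhere occurs in the discrete spectrum with multiplicity
\begin{equation}\label{eq:AMF}
|\calS_\psi|^{-1}\sum_{s\in\calS_\psi}\varepsilon_\psi(s)\prod_v\langle s,\pi_v\rangle.
\end{equation}
Here $\langle\cdot,\pi_v\rangle$ is a complex valued function on $\calS_{\psi_v}$ that depends only on $U_v$, $\psi_v$ and $\pi_v$. It equals $1$ if $U_v$ is split, $\psi_v$ is unramified, and $\pi_v$ is the corresponding unramified representation.
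\end{theorem}

The local functions are defined by endoscopic transfer. We will not need to know that they are characters at the finite places, nor that \eqref{eq:AMF} is at most $1$.

\subsection{The real place}\label{ss:real}
(References: \cite{AJ,AMR,VZ}, \cite[\S3.2]{Tai}.) At a real place, $\langle\cdot,\pi_\infty\rangle$ is a character if $\pi_\infty$ is in the Adams--Johnson packet of $\psi_\infty$, and is zero otherwise. Suppose that the positive weights are $i-\frac12$ for $1\le i\le m$, as for the trivial representation. The irreducible summands of $\psi_\infty$ divide $\{1,\dots,m\}$ into intervals $B$. Each summand comes from a block $\tau[d]$, and we put $d_B=d$. Either $|B|=d_B$, or $B=\{1,\dots,d_B/2\}$ and we call $B$ \emph{central}.

For a definite space, the packet consists of the trivial representation. In signature $(2,n)$ it has one member $\pi_B$ for each $B$. This member is cohomologically induced from a Levi subgroup whose only noncompact factor is $U(1,d_B-1)$, or $\SO(2,d_B-1)$ if $B$ is central. Its cohomology lies in the degrees
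\begin{equation}\label{eq:degrees}
n-d_B+1,\ n-d_B+3,\ \dots,\ n+d_B-1.
\end{equation}
If $s_{B'}$ acts by $-1$ on the summand $B'$ and trivially on the others, then
\begin{equation}\label{eq:sign}
\langle s_{B'},\pi_B\rangle=\prod_{i\in B'}(-1)^i\qquad(B'\ne B).
\end{equation}
Indeed, $\langle\cdot,\pi_B\rangle$ is the restriction of the character of $\{\pm1\}^m$ attached to a discrete series whose positive definite coordinate plane lies in $B$. That character records where the signs of the coordinate planes differ from those for the generic discrete series. For the latter, the positive planes are those with $i$ odd.

Let $B$ be central, and put $a=d_B$ and $g=(n+1-a)/2$. The cohomology of $\pi_B$ has dimension one in each degree \eqref{eq:degrees}, and is generated from degree $2g$ by the K\"ahler class. The lowest degree is carried by the $K_\infty$-type $E$ that is trivial on $\SO(2)$ and has highest weight $(2^g,0,\dots,0)$ on $\SO(n)$. The Langlands exponent of $\pi_B$ is $(\frac{a-1}2,\frac{a-3}2)$ if $a\ge4$, and $(\frac12,0)$ if $a=2$.

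We also meet signature $(1,n-1)$, with other regular weights. There a member of the packet has Langlands exponent $\frac{a-1}{2}$ if $\psi_\infty$ has a summand of the form $\chi[a]$ with $\chi$ a character, and is tempered otherwise.

\subsection{Galois representations and level one forms}\label{ss:galois}
Let $\tau$ be a self-dual cuspidal representation over $F$, and suppose that $\tau\ab^e$ has distinct integer weights at each real place. There is a semisimple $\ell$-adic Galois representation whose Frobenius eigenvalues are the Satake parameters of $\tau\ab^e$. It is unramified at $v\nmid\ell$ if and only if $\tau_v$ is unramified (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car}).

Let $W$ have even dimension, and let $\sigma$ be a discrete automorphic representation of $\SO(W)$ with distinct integer weights. By transfer to the general linear group \cite{Art,Shin}, $\sigma$ likewise has a Galois representation. It is unramified at each $v\nmid\ell$ where $\sigma_v$ has a vector fixed by a hyperspecial subgroup.

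\begin{theorem}[{\cite[Theorem F]{CL}}]\label{thm:CL}
Let $\tau$ be a self-dual cuspidal representation over $\bQ$, unramified at every prime. Suppose that its weights all lie in $\bZ$ or all lie in $\frac12+\bZ$, and are at most $11$. Then $\tau$ is one of
\[1,\ \Delta_{11},\ \Delta_{15},\ \Delta_{17},\ \Delta_{19},\ \Delta_{19,7},\ \Delta_{21},\ \Delta_{21,5},\ \Delta_{21,9},\ \Delta_{21,13},\ \Sym^2\Delta_{11}.\]
\end{theorem}

The subscripts are twice the positive weights, so $\Delta_w$ comes from the cusp form of weight $w+1$ for $\SL_2(\bZ)$. The largest weight of $\Sym^2\Delta_{11}$ is $11$. We have
\begin{equation}\label{eq:central}
L(\tfrac12,\tau)\ne0\qquad\text{for }\tau=\Delta_{11},\ \Delta_{15},\ \Delta_{19},\ \Delta_{19,7}.
\end{equation}
The first three cases hold because $\Delta$, $\Delta E_4$ and $\Delta E_4^2$ are positive on the imaginary axis. The last is needed only for $n=21$; see \cite[Proposition 9.3.39]{CL}.

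\subsection{Theta lifts}
Let $U$ be a quadratic space of odd dimension over $\bQ$, and let $U^+$ be its sum with a hyperbolic plane. For a cuspidal representation $\sigma$ of the metaplectic group $\Mp_{2j}$, write $\Theta_U(\sigma)$ for its theta lift, restricted to $\SO(U)$. We use the additive character for which the Kudla--Millson form of $V$ has positive weight.

\begin{theorem}[\cite{Moe,GJS,JSo,Ral}]\label{thm:theta}
Let $\pi$ be a cuspidal representation of $\SO(U)$, and let $s_0=\frac12\dim U-g>0$. Suppose that either a partial $L$-function $L^S(s,\pi)$, or an Eisenstein series on $\SO(U^+)$ induced from $\ab^s\otimes\pi$, has a pole at $s_0$.
\begin{enumerate}
\item There are $j\le g$ and a cuspidal $\sigma$ on $\Mp_{2j}$ with $\pi=\Theta_U(\sigma)$.
\item Let $U'$ be any of $U,U^+,U^{++},\dots$. Then $\Theta_{U'^+}(\sigma)$ is orthogonal to the cusp forms. Its constant term along the stabilizer of an isotropic line is a nonzero subspace of $\Ind(\ab^{j-\frac12\dim U'}\otimes\Theta_{U'}(\sigma))$.
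\end{enumerate}
\end{theorem}

\section{Controlling parameters: generalities}\label{s:general}

In this section $n\ge3$ is any odd integer.

\begin{theorem}\label{thm:levelone}
Let $\pi$ contribute to \eqref{eq:matsushima}, and let $\tau[d]$ be a block of its parameter with $d>c$. Then $\tau$ is unramified at every prime.
\end{theorem}

For split $\SO_5$ and $c=1$, this is part of Schmidt's description of the paramodular vectors in CAP representations \cite{Sch}. Our proof restricts $\pi$ to an even orthogonal group, on which the level at $p$ is hyperspecial by \eqref{eq:split}. The non-tempered branching laws of Gan, Gross and Prasad \cite{GGP} predict that $\tau$ survives this restriction, and we need only a weak unramified form of the prediction. To avoid questions of convergence, we first move $\pi$ to a definite group.

\subsection{An unramified branching law}
Let $k$ be a $p$-adic field with residue field of odd order $q$. Let $U=W\oplus C$ be a split quadratic space over $k$ of dimension $2m+1$, with $\dim C=c$. Assume that $H=\SO(W)$ is unramified, with hyperspecial subgroup $K_H$. For $\beta\in\bC^\times$, put
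\[\Sigma_\beta=\{\beta q^{c/2},\ \beta q^{c/2-1},\ \dots,\ \beta q^{-c/2}\}.\]

\begin{lemma}\label{lem:branch}
Let $\pi$ and $\sigma$ be irreducible unramified representations of $\SO(U)$ and $H$ with $\Hom_H(\pi,\sigma)\ne0$. Suppose that one of the following holds:
\begin{enumerate}
\item $\Sat(\pi)$ contains the multiset $\Sigma_\beta\sqcup\Sigma_{\beta^{-1}}$;
\item $\beta=\pm1$ and $\Sat(\pi)$ contains $\Sigma_\beta$.
\end{enumerate}
Then $\beta\in\Sat(\sigma)$.
\end{lemma}

\begin{proof}
Suppose (1) holds, and view $\beta$ as an unramified character. Then $\pi$ is a subquotient of some $I=\Ind_P((\beta\circ\det)\otimes\pi')$, where $P$ stabilizes an isotropic subspace of dimension $c+1$. Stratify the variety of such subspaces $Y$ by $j=\dim(Y\cap W)$. Since $\dim C=c$, we have $j\ge1$. This gives a finite filtration of $I|_H$ whose graded pieces are the compactly supported sections over the strata.

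The $j$th stratum fibres over the isotropic $j$-dimensional subspaces $Y_0\subset W$, which form at most two $H$-orbits. The fibre consists of subspaces of $Y_0^\perp/Y_0$. Let $Q\subset H$ be the stabilizer of $Y_0$. Its unipotent radical and its Levi factor $\GL(Y_0)$ act trivially on $Y_0^\perp/Y_0$, and hence on the fibre and on each $Y^\perp/Y$. On sections over the fibre, the radical therefore acts trivially, and $\GL(Y_0)$ acts by
\[\beta(\det)\,|\det|^{(\dim U-c-2)/2}.\]
The square root of the modulus of $Q$ is $|\det|^{(\dim W-j-1)/2}$. So the graded piece is a sum of representations
\[\Ind_Q^H\bigl(\beta(\det)|\det|^{(j-1)/2}\otimes\Xi\bigr),\]
with $\Xi$ smooth. The character of $\GL_j$ here has cuspidal support $\beta,\beta\ab,\dots,\beta\ab^{j-1}$.

Let $z$ be the spherical Hecke operator of $H$ whose Satake transform is the characteristic polynomial of the Satake parameter evaluated at $\beta$. It kills the $K_H$-invariants of each graded piece, so it is nilpotent on $I^{K_H}$. Since $\sigma^{K_H}$ is a subquotient of $I^{K_H}$, we get $\beta\in\Sat(\sigma)$.

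Suppose (2) holds. Twisting by the unramified quadratic character of the spinor norm, we may take $\beta=1$. If $W$ is not split, then $1\in\Sat(\sigma)$ automatically. Let $W$ be split, of dimension $2t+2=2m+1-c$. By the unramified theta correspondence, $\pi$ is the lift of an unramified representation of $\Mp_{2t}$. So it is a quotient of the Schwartz space $\calS(U^t)$. As a representation of $H$, this space is a sum of copies of $\calS(W^t)$. Hence some representation of $O(W)$ containing $\sigma$ occurs in the theta correspondence with $\Sp_{2t}$. By \cite[Theorem 2.5]{Kud86}, its cuspidal support contains the trivial character of $\GL_1$.
\end{proof}

\subsection{Passing to a definite group}
Let $\pi$ be as in Theorem~\ref{thm:levelone}, with parameter $\psi$, and fix a prime $p$.

\begin{lemma}\label{lem:definite}
There are a cyclic totally real field $F$ in which $p$ splits completely, a totally definite quadratic space $V^\sharp$ over $F$, and an automorphic representation $\pi^\sharp$ of $\SO(V^\sharp)$ with the following properties:
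\begin{enumerate}
\item $\pi^\sharp$ is trivial at the real places, and its parameter is the base change $\psi_F$;
\item $V^\sharp_w\cong V\otimes\bQ_p$ and $\pi^\sharp_w\cong\pi_p$ for all $w\mid p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T\ni p$ be a finite set of primes outside which $V$ is split and $\pi,\psi$ are unramified with the same Satake parameters. By \eqref{eq:AMF}, the function $f(s)=\prod_{v\in T}\langle s,\pi_v\rangle$ on $\calS_\psi$ is nonzero. The power sums of the numbers $f(s)^2$ cannot all vanish. So there is an even $k>0$ with $\sum_sf(s)^k\ne0$.

Choose a prime $\ell_0\notin T$ that splits completely in the field generated by $\mu_{2k}$ and the $k$th roots of the primes in $T$. Let $F\subset\bQ(\mu_{\ell_0})$ have degree $k$. Then $F$ is totally real, and all primes of $T$ split completely in it. Each nontrivial character of its Galois group ramifies at $\ell_0$, whereas the $\tau_i$ do not. So the $\tau_i$ remain cuspidal over $F$ \cite{AC}. Their weights are unchanged, so $\psi_F$ is a parameter and $\calS_{\psi_F}=\calS_\psi$.

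The root numbers in \eqref{eq:epsilon} are products of local signs, which are $1$ at the unramified places. Over $F$, each remaining sign is repeated $k$ times. Hence $\varepsilon_{\psi_F}=1$.

Changing a real space of signature $(2,n)$ to signature $(0,n+2)$ preserves the discriminant. Doing so at all $k$ real places preserves the product of the Hasse invariants. So there is a totally definite $V^\sharp$ isomorphic to $V\otimes F$ at every finite place. Define $\pi^\sharp$ to be trivial at the real places, to be $\pi_v$ at each place above $v\in T$, and to be the unramified representation given by $\psi_F$ elsewhere. The $k$ real places contribute the same quadratic character to \eqref{eq:AMF}, so these contributions cancel. The multiplicity of $\pi^\sharp$ is $|\calS_\psi|^{-1}\sum_sf(s)^k\ne0$.
\end{proof}

The trivial representation of an even orthogonal group has $0$ as a double weight, so \S\ref{ss:galois} does not apply to it directly. The congruence argument of Taylor \cite{Tay} fills this gap.

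\begin{lemma}\label{lem:congruence}
Let $H=\SO(W)$, with $W$ totally definite of even dimension at least $4$ over $F$. Let $\sigma$ be an automorphic representation of $H$ that is trivial at the real places and has a hyperspecial fixed vector at a finite place $w$. For large $\ell$, there is an $\ell$-adic Galois representation $\rho_\sigma$, unramified at $w$, whose Frobenius eigenvalues are $\Sat(\sigma_v)$ for almost all $v$.
\end{lemma}

\begin{proof}
Fix a neat level $K'$ of $\sigma$ that is hyperspecial at $w$, and a large ring of $\ell$-adic integers $\mathcal O$. Choose an algebraic representation of $\mathrm{Res}_{F/\bQ}H$ whose infinitesimal character has distinct weights at every real place, and a $K'_\ell$-stable $\mathcal O$-lattice $M$ in it. Given $N$, shrink $K'_\ell$ until it acts trivially on $M/\ell^N$. Modulo $\ell^N$, the algebraic modular forms with coefficients in $M$ are then a sum of copies of those with trivial coefficients.

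Let $\mathbf T$ be the $\mathcal O$-algebra generated, on forms with coefficients in $M$, by the Hecke operators giving the traces of the Satake parameters at the good places. The eigenvalues of $\sigma$ define a map $\mathbf T\to\mathcal O/\ell^N$. The algebra $\mathbf T$ is reduced. By \S\ref{ss:galois} and the Chebotarev theorem, it carries a pseudocharacter that is unramified at $w$ and sends Frobenius elements to these operators. Its images in $\mathcal O/\ell^N$ are compatible as $N$ varies. Their limit is the trace of the required $\rho_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levelone}]
Take $F$, $V^\sharp$ and $\pi^\sharp$ from Lemma~\ref{lem:definite}, and fix $w\mid p$. Approximate a basis of the lattice $\Lambda_p$ in \eqref{eq:split} by vectors of $V^\sharp$. They span a subspace $W$ of codimension $c$, and at $w$ they span a unimodular summand of $L\otimes\bZ_p$. So $K_p$ contains a hyperspecial subgroup of $H(F_w)$, where $H=\SO(W)$.

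Choose a nonzero form $\phi\in\pi^\sharp$ fixed by $K_p$ at $w$. By weak approximation, $\phi$ is nonzero at a point whose $w$-component is $1$. Translating by that point, we may assume $\phi(1)\ne0$. Since $H$ is definite, the restriction of $\phi$ to $H$ has a nonzero projection to an irreducible automorphic representation $\sigma$. This $\sigma$ satisfies the hypotheses of Lemma~\ref{lem:congruence}, and $\Hom_{H(F_v)}(\pi^\sharp_v,\sigma_v)\ne0$ for all finite $v$.

Put $e=0$ if $d$ is even and $e=\frac12$ if $d$ is odd. Let $v$ be a good place, let $\alpha\in\Sat(\tau_{F,v})$, and put $\beta=\alpha q^{-e}$. Since $d>c$ and $c$ is odd, the string of $\alpha$ contains $\Sigma_\beta$, and the string of $\alpha^{-1}$ contains $\Sigma_{\beta^{-1}}$. Thus Lemma~\ref{lem:branch}(1) applies, unless $\alpha=\pm1$ is a simple eigenvalue. In that case $\tau$ is orthogonal, so $e=0$ and Lemma~\ref{lem:branch}(2) applies. In both cases $\beta\in\Sat(\sigma_v)$.

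Let $\rho$ be the Galois representation of $\tau_F\ab^e$. For almost all Frobenius elements $\gamma$, the characteristic polynomial of $\rho(\gamma)$ divides the $(\dim\rho)$th power of that of $\rho_\sigma(\gamma)$. This condition is closed, so it holds for every $\gamma$. The normal subgroup $\ker\rho_\sigma$ therefore acts unipotently in $\rho$. It acts trivially because $\rho$ is semisimple. As it contains the inertia group at $w$, the representation $\rho$ is unramified at $w$. By \S\ref{ss:galois}, so is $\tau_{F,w}=\tau_p$.
\end{proof}

\section{Controlling parameters: specifics}\label{s:specific}

From now on $n\le21$. Theorem~\ref{thm:main} is a consequence of the next statement.

\begin{proposition}\label{prop:main}
Let $\pi$ contribute to \eqref{eq:matsushima} in a degree $2r\le n-c$. Then its contribution restricts, on each component of $S_K$, into the complex span of the classes $\lambda^{r-j}[Z_N]$.
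\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:main}]
The pure cohomology is the image of the intersection cohomology, and the classes $\lambda^{r-j}[Z_N]$ push forward to classes of the same kind on $X$. This settles the range $2r\le n-c$. If $2r\ge n+c$, hard Lefschetz gives $IH^{2r}=\lambda^{2r-n}IH^{2n-2r}$, and $2n-2r\le n-c$.
\end{proof}

Fix $\pi$ as in the proposition, with parameter $\psi$. We first determine the long blocks of $\psi$. Then we show that $\pi$ is a theta lift, and finally we pass from theta lifts to cycles.

\subsection{The long blocks}

\begin{lemma}\label{lem:shape}
We have $\psi=\psi'\boxplus1[a]$ with $a>c$ even, and $\pi_\infty=\pi_B$ for the central interval $B$. Every block $\tau[d]$ of $\psi'$ has $\dim\tau\ge2$. If $d\ge a$, then $d$ is odd and $\tau$ is one of the four representations in \eqref{eq:central}.
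\end{lemma}

\begin{proof}
Let $\tau[d]$ be any block with $d>c$. By Theorem~\ref{thm:levelone}, $\tau$ has level one. Its weights are at most $\frac n2-\frac{d-1}2$. If $d$ is even, they are integers at most $10$, so $\tau=1$ by Theorem~\ref{thm:CL}. If $d$ is odd, then $d\ge3$ and they are at most $\frac{19}2$. In that case $\tau$ is $\Delta_{17}$ or appears in \eqref{eq:central}.

Write $\pi_\infty=\pi_B$ and $a=d_B$. By \eqref{eq:degrees}, $a$ is even and $a\ge n+1-2r>c$. So $B$ comes from the block $1[a]$ and is central. Any block with $\dim\tau=1$ has the weight $\frac12$, so there is no other such block.

It remains to exclude a block $\tau_i[d_i]=\Delta_{17}[d]$ with $d>a$. All even $d_j$ are at most $a$, so every exponent in \eqref{eq:epsilon} is even, and $\varepsilon_\psi(s_i)=1$. At each prime $p$, the parameter of $\Delta_{17}$ has the form $\chi\oplus\chi^{-1}$. So $s_i$ lies in a torus centralizing $\psi_p$, and is trivial in $\calS_{\psi_p}$. At the real place, the interval of this block consists of $d$ consecutive integers centred at $9$. By \eqref{eq:sign},
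\[\langle s_i,\pi_\infty\rangle=(-1)^{9d}=-1.\]
The terms $s$ and $ss_i$ in \eqref{eq:AMF} now cancel, so $\pi$ would have multiplicity zero.
\end{proof}

Put
\[g=\frac{n+1-a}2,\qquad x=\frac{a-1}2=\frac n2-g.\]
If $g=0$, then $\pi$ is trivial and contributes only powers of $\lambda$. We assume $g\ge1$, and prove in the next two subsections that
\begin{equation}\label{eq:goal}
\pi\subseteq\sum_i\Theta_V(\sigma_i),
\end{equation}
where the $\sigma_i$ are cuspidal representations of $\Mp_{2g}$ and each $\Theta_V(\sigma_i)$ is a copy of $\pi$ in the discrete spectrum.

\subsection{Analysis: $\pi$ cuspidal}
We claim that $L^S(s,\pi)$ has a pole at $s_0=x+1=\frac12\dim V-g$. The block $1[a]$ contributes the values of $\zeta^S$ at $1,2,\dots,a$, and hence a simple pole. Another block $\tau[d]$ contributes the values $L^S(t,\tau)$ for
\[t=\tfrac{a-d}2+1,\ \tfrac{a-d}2+2,\ \dots,\ \tfrac{a+d}2.\]
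If $d<a$, then $t\ge\frac32$, and these values are finite and nonzero.

If $d>a$, then $t\in\frac12+\bZ$ and $\tau$ is as in \eqref{eq:central}. The completed $L$-function of $\tau$ is entire. It is nonzero at $t$, by the Euler product, the functional equation and \eqref{eq:central}. Its gamma factors are $\Gamma_\bC(t+u)$, where $u$ runs over the positive weights of $\tau$. Each $u$ exceeds $\frac{d-1}2$, because the weights of $\psi$ are distinct. So $t+u>0$ and the gamma factors are finite. The Euler factors at $S$ are finite as well, since $|t|\ge\frac12$. This proves the claim.

By Theorem~\ref{thm:theta}, $\pi=\Theta_V(\sigma)$ for a cuspidal $\sigma$ on $\Mp_{2j}$ with $j\le g$. If $j<g$, the unramified theta correspondence puts $p^{x+1}$ in $\Sat(\pi_p)$ for almost all $p$. By the Jacquet--Shalika bound, this requires a block $\tau[d]$ with $d$ even and $d>a$. There is none, so $j=g$, and \eqref{eq:goal} holds.

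\subsection{Analysis: $\pi$ residual}
As in \cite[\S\S5--6]{BLMM}, we descend the Witt tower. Write $V=V_1^+$, and $V_1=V_2^+$ if $V$ has Witt index $2$. Let $P_1$ and $P_2$ be the stabilizers of an isotropic line and of an isotropic plane containing it, and let $P_0=P_1\cap P_2$.

\begin{lemma}\label{lem:exponents}
The constant term of $\pi$ along $P_2$ has no cuspidal component. Any cuspidal component along $P_1$ has character $\ab^{-x}$ on $\GL_1$. Any cuspidal component along $P_0$ has character $\ab^{-x}\otimes\ab^{-x+1}$ on $\GL_1^2$, and can exist only if $a\ge4$.
\end{lemma}

\begin{proof}
A cuspidal component embeds $\pi$ in a representation induced from a cuspidal representation of the Levi subgroup. The orthogonal factor of the latter has a parameter. By \cite{JSh}, the general linear factors are therefore among the $\tau\ab^u$ with $\tau[d]$ a block of $\psi$ and $u\in\frac{d-1}2+\bZ$.

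For $P_2$ we get $\tau\ab^{-u}$ with $\dim\tau=2$, and $u>0$ by square-integrability. Here $\tau_\infty$ is a discrete series and $\SO(V_2\otimes\bR)$ is compact. So $\pi_\infty$ would have Langlands exponent $(u,u)$, contrary to \S\ref{ss:real}.

For $P_1$ and $P_0$ we get characters $\ab^u$ with $u\in\frac12+\bZ$. We identify them at one prime. Take the sum of the Galois representations of those $\tau$ that occur in $\psi'$ with $d$ even. None of these $\tau$ has the weight $0$, since $1[a]$ already has the weight $\frac12$. So the sum has no Hodge--Tate weight $0$. By Sen's theorem and the Chebotarev theorem, there is a good prime $p$ at which it has no Frobenius eigenvalue $1$.

At this prime, $\pi_p$ is a subquotient of $\Ind(\chi_1\otimes\dots\otimes\chi_g\otimes1_{\SO_{a+1}})$, and no $\chi_i$ has the form $\ab^u$ with $u\in\frac12+\bZ$. By the geometric lemma, in each character of the minimal Jacquet module of $\pi_p$, the entries of that form are $\ab^{-x},\ab^{-x+1},\dots,\ab^{-1/2}$, in this order. The lemma follows by Frobenius reciprocity.
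\end{proof}

By Lemma~\ref{lem:exponents} and Langlands' criterion, the constant terms of $\pi$ along $P_1$ are square-integrable on $\SO(V_1)$. They have no logarithmic terms, because the Casimir operator acts by a scalar and $x\ne0$. So the constant term gives an embedding
\begin{equation}\label{eq:constant}
\pi\hookrightarrow\bigoplus_i\Ind_{P_1}(\ab^{-x}\otimes\pi_1^{(i)}),
\end{equation}
with every projection nonzero. Each $\pi_1^{(i)}$ is an irreducible cuspidal or residual representation of $\SO(V_1)$, with parameter $\psi'\boxplus1[a-2]$. The group $\SO(V_1)$ has rank at most one. So we may choose each residual $\pi_1^{(i)}$ inside the residues at $s=x-1$ of the Eisenstein series of a single cuspidal representation $\pi_2$ of $\SO(V_2)$.

\begin{lemma}\label{lem:socle}
For $\pi_1=\pi_1^{(i)}$, the representation $\Ind(\ab^{-x}\otimes\pi_1)$ has exactly one irreducible subrepresentation. So does $\Ind(\ab^{-x+1}\otimes\pi_2)$, when $\pi_2$ is defined.
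\end{lemma}

\begin{proof}
It is enough to prove this at each place. At the real place, the Langlands exponent of $\pi_1$ is less than $x$ by \S\ref{ss:real}, and $\pi_2$ is a representation of a compact group. So the Langlands classification applies.

At a finite place the argument is standard (compare \cite[\S3]{AM}). Put $\nu=\ab^{-x}$, and let $\nu^{(k)}$ be the irreducible representation of $\GL_k$ induced from $\nu\otimes\dots\otimes\nu$. Embed $\pi_1$ in $\Ind(\nu^{(k)}\otimes\pi')$, with $\pi'$ irreducible and $k$ maximal. Since $\nu\ne\nu^{-1}$, the geometric lemma shows that $\nu^{(k+1)}\otimes\pi'$ occurs once in the Jacquet module of $\Ind(\nu^{(k+1)}\otimes\pi')$. It occurs in the Jacquet module of every irreducible subrepresentation, so there is only one. The same proof works for $\pi_2$.
\end{proof}

We now show that $\pi_1=\Theta_{V_1}(\sigma)$ for a cuspidal $\sigma$ on $\Mp_{2g}$.

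Suppose first that $\pi_1$ is cuspidal. By \eqref{eq:constant} and Langlands' description of the residual spectrum, an Eisenstein series induced from $\pi_1$ has a pole at $x=\frac12\dim V_1-g$. So $\pi_1=\Theta_{V_1}(\sigma)$, with $\sigma$ on $\Mp_{2j}$ and $j\le g$. By the correspondence of infinitesimal characters, the weights of $\pi_1$ include $\frac12,\frac32,\dots,\frac n2-1-j$. They do not include $x=\frac n2-g$, so $j=g$.

Suppose next that $\pi_1$ is residual. The same argument, one step lower in the tower, gives $\pi_2=\Theta_{V_2}(\sigma)$ with $\sigma$ on $\Mp_{2g}$. By Theorem~\ref{thm:theta}(2), $\Theta_{V_1}(\sigma)$ is orthogonal to the cusp forms and has constant term in $\Ind(\ab^{-x+1}\otimes\pi_2)$. It is square-integrable because $x>1$, and hence semisimple. By Lemma~\ref{lem:socle}, it has the same constant terms as $\pi_1$. A form orthogonal to the cusp forms is determined by its constant terms, so $\pi_1=\Theta_{V_1}(\sigma)$.

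Write $\sigma_i$ for the representation obtained from $\pi_1^{(i)}$. By the tower property, the cuspidal exponents of $\Theta_V(\sigma_i)$ are those listed in Lemma~\ref{lem:exponents}. So $\Theta_V(\sigma_i)$ is square-integrable, and it is orthogonal to the cusp forms. For such forms the constant term along $P_1$ is injective. It identifies $\Theta_V(\sigma_i)$ with the unique irreducible subrepresentation of $\Ind(\ab^{-x}\otimes\pi_1^{(i)})$, which is also the $i$th projection of $\pi$ in \eqref{eq:constant}. This proves \eqref{eq:goal}.

\subsection{From theta lifts to cycles}
This last step follows the method of \cite{BMM}. We include it because our $g$ lies outside their range.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By \eqref{eq:goal}, we may assume $\pi=\Theta_V(\sigma)$ with $\sigma$ cuspidal on $\Mp_{2g}$. By \S\ref{ss:real}, it suffices to treat the degree $2g$. Let $\calP$ be the Fock model of the real Weil representation. The theta integral gives a surjection $\calP\otimes\sigma_\infty^\vee\to\pi_\infty$ that is invariant under $\mathfrak{sp}_{2g}$. By Howe \cite[\S3]{How}, $\calP=\mathcal U(\mathfrak{sp}_{2g})\calH$, where $\calH$ is the space of harmonics for $O(n)\times O(2)$. So the surjection is nonzero on $\calH[E]\otimes\sigma_\infty^\vee$, where $\calH[E]$ is the $E$-isotypic part.

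Put $\kappa=\frac n2+1$. Since $2g<n$, the decomposition of Kashiwara and Vergne \cite{KV} shows that $\calH[E]$ has at most two summands. On one, $O(2)$ acts trivially. On the other, which exists for $g\ge2$, it acts by the determinant. Their types under the cover of $U(g)$ are
\[(\kappa,\dots,\kappa)\qquad\text{and}\qquad\mu=(\kappa,\dots,\kappa,\kappa-1,\kappa-1).\]
The infinitesimal character of $\sigma_\infty$ is $(\kappa-1,\dots,\kappa-g)$. If the unitary representation $\sigma_\infty$ contained $\mu$, Parthasarathy's Dirac inequality would give
\[\sum_i(\mu_i-i)^2\ge\sum_i(\kappa-i)^2.\]
This says $(\kappa-g-1)^2\ge(\kappa-g+1)^2$, which is false. So the surjection is nonzero on the first summand.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The first summand is the image of $E\subset\bigwedge^{2g}\mathfrak p$ under the Kudla--Millson form $\varphi_{KM}\in\Hom_{K_\infty}(\bigwedge^{2g}\mathfrak p,\calP)$; see \cite{KM,BMM}. Hence the forms
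\[\eta=\int\theta(h,\varphi_{KM}\otimes\varphi_f)\,\overline{\phi(h)}\,dh,\qquad\phi\in\sigma,\quad\varphi_f\in\calS(V(\bA_f)^g),\]
span a nonzero $G(\bA_f)$-stable subspace of $\Hom_{K_\infty}(\bigwedge^{2g}\mathfrak p,\pi)\cong\pi_f$. They therefore span all of it, and those with $K$-invariant $\varphi_f$ span the $K$-invariants.

By the theorem of Kudla and Millson \cite{KM,Kud97}, for each $h$ the de Rham class of $\theta(h,\varphi_{KM}\otimes\varphi_f)$ lies in the span of the classes $\lambda^{g-j}[Z_N]$ on the components of $S_K$. This span is finite dimensional, so it also contains the class of $\eta$.
\end{proof}

\section{The boundary}\label{s:boundary}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
The cohomology of $\overline X$ is the $\Gamma/\Gamma'$-invariant part of that of $\overline{X}{}'$. Let $D$ run over the boundary divisors of $\overline{X}{}'$. There is an exact sequence of polarizable Hodge structures
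\[\Bigl(\bigoplus_DH^{2r-2}(D)(-1)\Bigr)^{\Gamma/\Gamma'}\longrightarrow H^{2r}(\overline X)\longrightarrow W_{2r}H^{2r}(X)\longrightarrow0.\]
By Theorem~\ref{thm:main}, algebraic classes surject onto the last term. It remains to examine the first.

A divisor $D$ over a zero-dimensional cusp is a smooth projective toric variety, so its cohomology is algebraic. A divisor over a one-dimensional cusp compactifies a smooth family $f\colon A\to Y$ over an affine modular curve. The fibres are isogenous to the $(n-2)$th power of the corresponding elliptic curve, and the components of $D\smallsetminus A$ are toric. Modulo algebraic classes from these components, $H^{2j}(D)$ is the pure part of $H^{2j}(A)$. This has two pieces,
\[H^0(Y,R^{2j}f_*\bQ)\qquad\text{and}\qquad W_{2j}H^1(Y,R^{2j-1}f_*\bQ).\]
The first consists of $\SL_2$-invariants in the cohomology of a fibre. These are generated in degree $2$ by classical invariant theory, so they lift to products of divisor classes on $D$. For the second, $R^{2j-1}f_*\bQ$ is a sum of Tate twists of odd symmetric powers $\Sym^k$ of the standard local system. By Eichler--Shimura theory, the pure part of $H^1(Y,\Sym^k)$ has types $(k+1,0)$ and $(0,k+1)$. So the second piece has no class of type $(j,j)$. This proves (1).

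For (2), consider the classes in $H^{2r}(\overline X,\bQ_\ell(r))$ fixed by an open subgroup of the Galois group. By Faltings' Hodge--Tate decomposition, they form a space of dimension at most $h^{r,r}(\overline X)$. By (1), the algebraic classes already span a subspace of this dimension. Averaging over the Galois group gives the statement over the field of definition.

For (3), let $I\subset L$ be the primitive isotropic plane defining a one-dimensional cusp. The lattice $L+(I_\bQ\cap L^\vee)$ is even, so it equals $L$. Hence $L\to I^\vee$ is surjective, and $I$ lies in an orthogonal summand of $L$ that is a sum of two unimodular hyperbolic planes. Let $\gamma$ act by $-1$ on this summand and by $+1$ on its complement. Then $\gamma\in\Gamma$. It preserves $D$, acts trivially on $Y$, and acts by $-1$ on $R^{2j-1}f_*\bQ$. So the second piece has no invariants, and $H^{2r}(\overline X,\bQ)$ is algebraic.

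Finally, spread out $\overline{X}{}'$, the group action and a spanning set of cycles over a ring of $S$-integers. By smooth and proper base change, their specializations span $H^{2r}$ of the geometric fibre of $\overline X$ at all but finitely many primes.
\end{proof}

\end{document}
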